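\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\sat}{\mathrm{sat}}

\title{Tight semidefinite approximations for maximum edge bicliques}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how well one can approximate the parameter $g(G)$, the largest product $|A|\cdot|B|$ over the biindependent pairs $(A,B)$ of a bipartite graph $G$ with $n$ vertices. Up to complementation this is the maximum edge biclique problem, for which the best known approximation ratio is roughly $n/\log n$. We give a randomized polynomial-time algorithm with ratio $n/(\log n)^{\Omega(\log\log n)}$. It rounds the Lasserre bounds $g_r(G)$, and we show that this unusual ratio is the true one for the hierarchy: for fixed $\gamma>0$ and every order $r$ between $(\log n)^{\gamma}$ and $(\log n)^{O(\log\log n)}$, the largest value of $g_r(G)/g(G)$ is $n/(\log n)^{\Theta(\log\log n)}$. The same construction shows that a substantially better polynomial-time algorithm would distinguish planted from random instances of a noisy linear constraint satisfaction problem in subexponential time.
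\end{abstract}

\section{Introduction}

Let $G=(V_1\cup V_2,E)$ be a bipartite graph with $n$ vertices. A pair $(A,B)$ with $A\subseteq V_1$ and $B\subseteq V_2$ is \emph{biindependent} if $G$ has no edge between $A$ and $B$. This paper is about the parameter
\[
g(G):=\max\{|A|\cdot|B| : (A,B)\text{ is biindependent in }G\}.
\]
The simplest biindependent pairs are the \emph{stars}, which consist of one vertex together with its non-neighbors on the opposite side. Write $d(G)$ for the largest number of such non-neighbors of a vertex. Stars already give a first approximation.

\begin{lemma}\label{lem:star}
If $(A,B)$ is optimal for $g(G)$, then $d(G)\le g(G)\le \min\{|A|,|B|\}\cdot d(G)$.
\end{lemma}
\begin{proof}
The first inequality comes from a largest star. If $A$ and $B$ are nonempty, then both have at most $d(G)$ elements, which gives the second one. Otherwise $g(G)=0$.
\end{proof}

So the ratio $n$ is trivial, and the question is how much of it can be saved. Our answer is a power of
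\[
\Lambda=\Lambda(n):=(\log n)^{\log\log n}=2^{(\log\log n)^2},
\]
where all logarithms are in base 2. Below we recall what was known, state the results, and outline why this function appears.

\subsection*{Bicliques and their approximation.}

Exchanging edges and non-edges between $V_1$ and $V_2$ turns $g(G)$ into the largest number of edges of a biclique. The same problem in an arbitrary graph reduces to computing $g(\cdot)$ for a bipartite graph with twice as many vertices. We refer to Laurent, Polak and Vargas \cite{LPV} for this reduction and for applications, which include cross-intersecting families and lower bounds on the nonnegative rank.

Peeters \cite{Peeters} showed that computing $g(G)$ is NP-hard. Building on work of Khot \cite{Khot}, Amb\"uhl, Mastrolilli and Svensson \cite{AMS} ruled out an approximation scheme, unless NP has randomized subexponential algorithms. Manurangsi \cite{Man18} ruled out the ratio $n^{1-\varepsilon}$, assuming the Small Set Expansion Hypothesis and $\mathrm{NP}\not\subseteq\mathrm{BPP}$.

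On the algorithmic side, Feige \cite{Feige04} approximates the clique number within $n/\widetilde\Omega(\log^3n)$, where the tilde hides powers of $\log\log n$. Manurangsi \cite{Man26}, improving on \cite{CJO}, recently obtained a ratio of the same form for balanced bicliques. For $g(G)$ he reports that nothing is known beyond the ratio $n/\widetilde\Omega(\log n)$ obtained by enumeration. He asks whether a ratio similar to the balanced one is possible, and notes that it is unclear how to round a semidefinite relaxation in this setting. Our first result answers this question, with a saving that exceeds every fixed power of $\log n$.

\begin{theorem}\label{thm:alg}
There is a randomized polynomial-time algorithm that approximates $g(G)$ within a factor $O(n/\Lambda^{1/1000})$. The same holds for maximum edge bicliques in arbitrary graphs.
\end{theorem}

Here and later an approximation algorithm must return a feasible pair, which has the stated quality with probability at least $2/3$. We have not tried to optimize any constant.

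\subsection*{Semidefinite approximations.}

Following Lasserre \cite{Lasserre}, the paper \cite{LPV} defines semidefinite bounds $g_1(G)\ge g_2(G)\ge\dots\ge g(G)$, recalled in Section~\ref{sec:lasserre}, and studies the first of them in detail. A numerical comparison of the low orders with other bounds appears in \cite{EG}. Our second result determines the worst-case quality of the hierarchy at the higher orders.

\begin{theorem}\label{thm:gap}
Fix $0<\gamma\le 1$ and let $n$ be sufficiently large.
\begin{description}
\item[(i)] If $r\ge(\log n)^\gamma$, then every bipartite graph $G$ with $n$ vertices satisfies
\[
g_r(G)\le \frac{2n}{\Lambda^{\gamma/200}}\cdot g(G).
\]
\item[(ii)] If $1\le r\le n^{1/10}$, then some bipartite graph $G$ with $n$ vertices satisfies
\[
g(G)\le r^4(\log n)^{21}\,n\qquad\text{and}\qquad g_r(G)\ge \frac{n^2}{\Lambda^{81}}.
\]
\end{description}
\end{theorem}

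\begin{corollary}\label{cor:gap}
Fix $\gamma,c>0$. For $(\log n)^\gamma\le r\le\Lambda^c$, the largest ratio $g_r(G)/g(G)$ over the bipartite graphs with $n$ vertices and $g(G)>0$ is $n/(\log n)^{\Theta(\log\log n)}$.
\end{corollary}

The program defining $g_r(G)$ has size $n^{O(r)}$. So Theorem~\ref{thm:alg} cannot be improved with these bounds, apart from the constant in the exponent, even if quasi-polynomial time is allowed. For comparison, Tulsiani's Lasserre gap for the stability number \cite{Tulsiani} is the much smaller quantity $n/2^{O(\sqrt{\log n\log\log n})}$.

The graphs in Theorem~\ref{thm:gap}(ii) also give a barrier for general algorithms. In Proposition~\ref{prop:planted} we show that a polynomial-time algorithm with ratio $n/\Lambda^{82}$ would detect planted solutions of certain noisy linear systems in subexponential time. This is evidence of an average-case nature. We do not prove a matching hardness result under a worst-case assumption.

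\subsection*{Where the ratio comes from.}

By Lemma~\ref{lem:star} we may assume that both sides of an optimal pair are large. We then have to find a pair whose product is well above $n$. Our algorithm passes to smaller and smaller sets $U_1\subseteq V_1$ and $U_2\subseteq V_2$, on which the semidefinite solution becomes denser, until few edges remain between them. The difficulty is to keep one side large. If $U_1$ is a $\delta$-fraction of $V_1$, then we need more than $1/\delta$ vertices from $U_2$. So the edge density must drop below $\delta$, and this makes the next step on $U_1$ more expensive.

We therefore treat the two sides differently. Shrinking $U_2$ is cheap, and we use it to remove all significant correlations on that side, down to size $1/D$ with $D=(\log n)^{\Omega(1)}$. After that, the presence of many edges forces correlations of size at least $\sqrt D$ on $U_1$. Each step on $U_1$ thus gains a power of $\log n$ and replaces $\delta$ by a power of $\delta$. There is room for about $\log\log n$ such steps, for a total gain of $\Lambda^{\Omega(1)}$.

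The lower bound has the same structure. It superimposes up to $\log\log n$ graphs of doubly exponentially growing scales. Each of them excludes biindependent pairs in one range of sizes and costs the relaxation a power of $\log n$.

Several ingredients come from earlier work. The use of nonnegative odd moments to turn negative correlations into positive ones is due to Kelley and Meka \cite{KM}; see \cite{AFKLM} for a version for matrices. Lovett \cite{Lovett} recently used additive combinatorics in a quasi-polynomial time approximation algorithm for independent sets, which also begins by finding a large sparse set. Reweighting a moment solution by a high power of a polynomial follows \cite{BKS14,BKS17}. A single scale of our lower bound uses the moment solutions for linear systems of Grigoriev, Schoenebeck and Tulsiani \cite{Grigoriev,Schoenebeck,Tulsiani}, over a large alphabet as in \cite{BCGVZ}, and random dispersers as in \cite{Zuckerman}. The link between random constraints and bicliques goes back to Feige \cite{Feige02}. What we add is the asymmetric rounding and the combination of many scales, in both directions.

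\subsection*{Organization of the paper.}

Section~\ref{sec:lasserre} collects the facts we need about the bounds $g_r(G)$. Section~\ref{sec:rounding} contains the rounding procedure, from which we derive Theorems~\ref{thm:alg} and~\ref{thm:gap}(i) in Section~\ref{sec:upper}. In Section~\ref{sec:lower} we construct the graphs for Theorem~\ref{thm:gap}(ii) and treat planted systems. Section~\ref{sec:concluding} lists some consequences and open questions. One proof, which follows a known argument, is given in Appendix~\ref{app:functional}.

\subsection*{Some notation and preliminaries.}

We use one variable $x_v$ for each vertex $v$, and $\R[x]_k$ is the space of polynomials of degree at most $k$. For a nonempty vertex set $U$ we put $x(U):=\sum_{v\in U}x_v$ and $\ell_U:=x(U)/|U|$. The \emph{edge density} between $W_1\subseteq V_1$ and $W_2\subseteq V_2$ is the fraction of pairs in $W_1\times W_2$ that are edges. We write $t_+:=\max\{t,0\}$.

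A nonnegative sequence $c_0,\dots,c_k$ is \emph{log-convex} if $c_i^2\le c_{i-1}c_{i+1}$ for $0<i<k$. If moreover $c_0,c_1>0$, then the ratios $c_{i+1}/c_i$ are nondecreasing, and hence
\begin{equation}\label{eq:logconvex}
(c_i/c_0)^{1/i}\ \text{ is nondecreasing in } i\in\{1,\dots,k\}.
\end{equation}

\section{The Lasserre bounds for \texorpdfstring{$g(G)$}{g(G)}.}\label{sec:lasserre}

In this section we recall the bounds $g_r(G)$ in their moment form and record some basic inequalities.

Let $I_{G,2r}$ be the span of the polynomials $(x_v^2-x_v)P$ and $x_ux_vP$, where $v$ is a vertex in the first case, $\{u,v\}\in E$ in the second case, and $P\in\R[x]_{2r-2}$. Let $\calL_r(G)$ be the set of linear maps $L:\R[x]_{2r}\to\R$ such that
\[
L(1)=1,\qquad L(Q^2)\ge0\ \text{ for all } Q\in\R[x]_r,\qquad L=0\ \text{ on } I_{G,2r}.
\]
Then
\begin{equation}\label{eq:gr}
g_r(G)=\max\{L(x(V_1)\,x(V_2)) : L\in\calL_r(G)\}.
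\end{equation}
In \cite{LPV} the parameter is defined by the dual sum-of-squares program; the two values agree by strong duality (see \cite[Section~3.1]{LPV} and \cite{JH}). Every $L\in\calL_r(G)$ satisfies $0\le L(x_v^2)=L(x_v)\le1$ and thus $|L(x_ux_v)|\le 1$. In particular $g_r(G)\le|V_1|\cdot|V_2|$.

\begin{lemma}\label{lem:pos}
Let $L\in\calL_r(G)$ and let $P$ be a polynomial with nonnegative coefficients.
\begin{description}
\item[(i)] If $\deg P+\deg Q_i\le r$ for $i=1,2$, then $L(PQ_i^2)\ge0$ and
$L(PQ_1Q_2)^2\le L(PQ_1^2)\,L(PQ_2^2)$.
\item[(ii)] If $\deg P<r$, then $0\le L(P\ell_U)\le L(P)$ for every nonempty vertex set $U$.
\end{description}
\end{lemma}
\begin{proof}
Let $\mu$ be a monomial with $\deg\mu+\deg Q\le r$. Then $\mu Q^2-(\mu Q)^2\in I_{G,2r}$, so $L(\mu Q^2)\ge0$. Hence $Q\mapsto L(PQ^2)$ is a positive semidefinite form on $\R[x]_{r-\deg P}$, which gives (i). For (ii), use $L(Px_v)=L(Px_v^2)\ge0$ and $L(P(1-x_v))=L(P(1-x_v)^2)\ge0$, and average over $v\in U$.
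\end{proof}

The next lemma is the analog of Lemma~\ref{lem:star} for the relaxation.

\begin{lemma}\label{lem:starsdp}
For $r\ge4$ we have $\sqrt{g_r(G)}\le d(G)\le g(G)$.
\end{lemma}
\begin{proof}
Let $L\in\calL_r(G)$, and set $a:=x(V_1)$, $b:=x(V_2)$ and $d:=d(G)$. Let $\mu$ be a monomial of degree at most 3 that contains a variable $x_v$ with $v\in V_2$. Then $L(\mu x_u)=0$ for the neighbors $u$ of $v$, and $L(\mu x_u)\le L(\mu)$ for the other $u\in V_1$. So $L(\mu a)\le d\,L(\mu)$, and the same holds with the two sides exchanged. This gives
$L(ab)^2\le L(a^2b^2)\le d\,L(ab^2)\le d^2L(ab)$, and thus $L(ab)\le d^2$.
\end{proof}

We also need the standard fact that \eqref{eq:gr} can be solved approximately.

\begin{lemma}\label{lem:solve}
In time $n^{O(r)}$ one can find a rational $L\in\calL_r(G)$ with $L(x(V_1)x(V_2))\ge g_r(G)-\frac12$.
\end{lemma}
\begin{proof}
Use as coordinates the values of $L$ at the square-free monomials supported on nonempty independent sets of size at most $2r$. The only constraint is that the moment matrix, indexed by the independent sets of size at most $r$, is positive semidefinite. The feasible region lies in the cube with side $[-1,1]$. The uniform distribution on the independent sets of size at most $2r$ gives a feasible point with a positive definite moment matrix of bit size $n^{O(r)}$. So the region contains a known ball of radius $2^{-n^{O(r)}}$, and the ellipsoid method applies \cite{GLS}.
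\end{proof}

\section{Rounding the Lasserre bounds.}\label{sec:rounding}

The goal of this section is the following result, which contains the main work for both upper bounds.

\begin{theorem}\label{thm:round}
Let $D\ge2^{24}$ be a power of $4$, let $K\ge D$ be a power of $2$, and let $r\ge4D\log(2K)$. Assume that $V_1\ne\emptyset$, that
\begin{equation}\label{eq:size}
\log|V_2|\ge36\,D\,(\log K)^3\,K^{10/\log D},
\end{equation}
and that $L\in\calL_r(G)$ satisfies $L(x(V_1)x(V_2))\ge|V_1|\cdot|V_2|/K$. Then $G$ has a biindependent pair $(A,B)$ with
\[
|A|\cdot|B|\ge K^3\,|V_1|.
\]
If $L$ is rational, such a pair can be found in time polynomial in $n^r$ and the bit size of $L$.
\end{theorem}

The map $L$ stays fixed throughout the section. We set
\[
\eta:=1/D,\qquad m:=D\log(2K),
\]
so that $4m\le r$, $1/K\le\eta$ and $(2K)^{-1/m}=2^{-\eta}\ge1-\eta$.

\subsection{A potential function.}

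For nonempty sets $U_1\subseteq V_1$ and $U_2\subseteq V_2$ we define
\[
F:=\ell_{U_1}\ell_{U_2},\qquad \Theta(U_1,U_2):=L(F^{2m})^{1/(2m)}.
\]
If $L$ is the evaluation at a biindependent pair, this is the product of the densities of the pair in $U_1$ and $U_2$. By Lemma~\ref{lem:pos}, the sequence $L(F^i)$, $0\le i\le2m$, is nonnegative, nonincreasing and log-convex, and it starts at 1. So, using \eqref{eq:logconvex},
\begin{equation}\label{eq:theta}
L(F)\le\Theta(U_1,U_2)\le1\qquad\text{and}\qquad L(F^{2m-2})\le\Theta(U_1,U_2)^{2m-2}.
\end{equation}
In particular $\Theta(V_1,V_2)\ge1/K$.

Now fix $U_1,U_2$ with $\Theta:=\Theta(U_1,U_2)\ge1/K$. The formula $\langle P,Q\rangle:=L(PQ)/\Theta^{2m}$ defines a positive semidefinite form on $\R[x]_{2m}$. After factoring out its kernel we treat it as an inner product. Consider the polynomials
\[
f_0:=F^m,\qquad f_v:=x_v\,F^m/\ell_{U_i}\quad(v\in U_i,\ i=1,2),
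\]
which have degree $2m$ and nonnegative coefficients. For $u,v\in U_1\cup U_2$ set
\[
y_v:=\langle f_0,f_v\rangle,\qquad Y_{uv}:=\langle f_u,f_v\rangle.
\]

\begin{lemma}\label{lem:vectors}
We have $\langle f_0,f_0\rangle=1$, $0\le y_v\le K$ and $0\le Y_{uv}\le K^2$. Moreover $Y_{uv}=0$ if $\{u,v\}\in E$, and the average of $y_v$ over each of $U_1$ and $U_2$ equals $1$.
\end{lemma}
\begin{proof}
The first claim is the definition of $\Theta$, and nonnegativity follows from Lemma~\ref{lem:pos}. For $v\in U_1$, Lemma~\ref{lem:pos}(ii) and \eqref{eq:theta} give
\[
Y_{vv}=\Theta^{-2m}L(x_v^2\,\ell_{U_2}^2F^{2m-2})\le\Theta^{-2m}L(F^{2m-2})\le\Theta^{-2}\le K^2,
\]
and likewise for $v\in U_2$. The upper bounds now follow from the Cauchy--Schwarz inequality. If $\{u,v\}\in E$, then $f_uf_v\in I_{G,2r}$. Finally, the average of $f_v$ over $U_i$ is $f_0$.
\end{proof}

One may think of $Y_{uv}/y_u$ as the relative density at $v$ after conditioning on $u$. Conditioning on $u$ could destroy the solution on the other side. The next lemma avoids this: a conditional gain on one side increases $\Theta$ without any change of $L$.

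\begin{lemma}\label{lem:increment}
Let $i\in\{1,2\}$, let $u\in U_i$ with $y_u\ge1/2$, and let $\tau>0$. Assume that $U'\subseteq U_i$ is nonempty and that $Y_{uv}\ge\tau y_u$ for all $v\in U'$. Then replacing $U_i$ by $U'$ gives a pair with potential $\Theta'\ge(1-\eta)\,\tau\,\Theta$.
\end{lemma}
\begin{proof}
By symmetry assume $i=1$. For $0\le k\le m$ set
\[
c_k:=\big\langle f_u,\ \ell_{U_2}^m\,\ell_{U_1}^{m-k}\,\ell_{U'}^{k}\big\rangle .
\]
Then $c_0=y_u$, and $c_1$ is the average of $Y_{uv}$ over $v\in U'$, so $c_1\ge\tau c_0$. For $0<k<m$ apply Lemma~\ref{lem:pos}(i) with $Q_1=\ell_{U_1}$, $Q_2=\ell_{U'}$ and $P=f_u\,\ell_{U_2}^m\ell_{U_1}^{m-k-1}\ell_{U'}^{k-1}$, which has degree $4m-2$. This shows that the nonnegative sequence $(c_k)$ is log-convex. Hence $c_m\ge\tau^mc_0\ge\tau^m/2$ by \eqref{eq:logconvex}.

On the other hand, $(\ell_{U'}\ell_{U_2})^m$ has norm $(\Theta'/\Theta)^m$ and $f_u$ has norm at most $K$. So $c_m\le K(\Theta'/\Theta)^m$. Combining both bounds gives $\Theta'/\Theta\ge(2K)^{-1/m}\tau\ge(1-\eta)\tau$.
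\end{proof}

\subsection{One step of the rounding.}

We now show that one can either find a sparse pair of sets or increase the potential. Note the asymmetry between (b) and (c): the gain on $U_2$ is small, while the gain on $U_1$ is large.

\begin{proposition}\label{prop:step}
Assume $\Theta(U_1,U_2)\ge1/K$ and let $p\ge8$ be an even integer. Then one can find one of the following.
\begin{description}
\item[(a)] Sets $W_i\subseteq U_i$ with $|W_i|\ge K^{-2}|U_i|$ for $i=1,2$, whose edge density is at most $D^{-p/8}$.
\item[(b)] A set $U'\subseteq U_2$ with $|U'|\ge K^{-5p}|U_2|$ and $\Theta(U_1,U')\ge(1+\eta)\,\Theta(U_1,U_2)$.
\item[(c)] A number $t\ge\sqrt D$ and a set $U'\subseteq U_1$ with $|U'|\ge t^{-2p}K^{-2}|U_1|$ and $\Theta(U',U_2)\ge t\,\Theta(U_1,U_2)$.
\end{description}
\end{proposition}
\begin{proof}
Set $W_i:=\{v\in U_i:y_v\ge1-\eta\}$. By Lemma~\ref{lem:vectors} we have $1\le1-\eta+K|W_i|/|U_i|$, and thus $|W_i|\ge\eta|U_i|/K\ge K^{-2}|U_i|$. For $u,v\in W_1\cup W_2$ define
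\[
R(u,v):=\frac{Y_{uv}}{y_uy_v},\qquad\text{so that}\qquad 0\le R(u,v)\le4K^2\le K^3.
\]
Consider the vectors $a_u:=f_u/y_u$ for $u\in W_1$ and $b_v:=f_v/y_v-f_0$ for $v\in W_2$. They satisfy
\begin{equation}\label{eq:gram}
\langle a_u,a_{u'}\rangle=R(u,u'),\qquad\langle a_u,b_v\rangle=R(u,v)-1,\qquad\langle b_v,b_{v'}\rangle=R(v,v')-1.
\end{equation}
We write $\E_{ij}$ for the average over all ordered pairs in $W_i\times W_j$.

\medskip\noindent\textbf{Correlations on $W_2$.}
Suppose that for some $u\in W_2$ the set $U':=\{v\in W_2:R(u,v)\ge1+4\eta\}$ has size at least $K^{-4(p+1)}|W_2|$. Then $|U'|\ge K^{-4p-6}|U_2|\ge K^{-5p}|U_2|$. Lemma~\ref{lem:increment} applies with $\tau=(1+4\eta)(1-\eta)$. Since $(1+4\eta)(1-\eta)^2\ge1+\eta$, we obtain (b).

So assume that there is no such $u$. Then
\[
\E_{22}(R-1)_+^{p+1}\le(4\eta)^{p+1}+K^{-4(p+1)}K^{3(p+1)}\le2(4\eta)^{p+1}.
\]
By \eqref{eq:gram}, $\E_{22}(R-1)^{p+1}$ is the squared norm of the average of the tensors $b_v^{\otimes(p+1)}$, so it is nonnegative. As $p+1$ is odd, this implies
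\[
\E_{22}|R-1|^{p+1}\le2\,\E_{22}(R-1)_+^{p+1}\le(8\eta)^{p+1}.
\]
By Jensen's inequality we conclude that
\begin{equation}\label{eq:side2}
\E_{22}(R-1)^p\le(8/D)^p.
\end{equation}

\noindent\textbf{Correlations on $W_1$.}
Let $t$ range over the powers of two with $t\ge\sqrt D$. Suppose that for some $t$ and some $u\in W_1$ the set $U':=\{v\in W_1:R(u,v)\ge4t\}$ has size at least $t^{-2p}|W_1|$. Then Lemma~\ref{lem:increment} applies with $\tau=2t$, and we obtain (c). Otherwise, splitting the values of $R$ into the intervals $[0,4\sqrt D)$ and $[4t,8t)$ gives
\begin{equation}\label{eq:side1}
\E_{11}R^p\le(4\sqrt D)^p+\sum_t(8t)^p\,t^{-2p}\le(4\sqrt D)^p+2\le(8\sqrt D)^p.
\end{equation}

\noindent\textbf{The remaining case.}
Assume that both \eqref{eq:side2} and \eqref{eq:side1} hold. We have $R=0$ on the edges, and $p$ is even. So the edge density between $W_1$ and $W_2$ is at most $\E_{12}(R-1)^p$. Let $\bar a$ and $\bar b$ be the averages of the tensors $a_u^{\otimes p}$ and $b_v^{\otimes p}$. By \eqref{eq:gram} and the Cauchy--Schwarz inequality,
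\[
\E_{12}(R-1)^p=\langle\bar a,\bar b\rangle\le\big(\E_{11}R^p\cdot\E_{22}(R-1)^p\big)^{1/2}\le\big(64/\sqrt D\big)^{p/2}\le D^{-p/8},
\]
where the last step uses $D\ge2^{24}$. This is (a).
\end{proof}

\subsection{Proof of Theorem \ref{thm:round}.}

Start with $(U_1,U_2)=(V_1,V_2)$. Given the current pair, set
\[
s:=\log\frac{K^6|V_1|}{|U_1|},\qquad p:=8\Big\lceil\frac{s}{\log D}\Big\rceil,
\]
and apply Proposition~\ref{prop:step}. In cases (b) and (c) replace the relevant set by $U'$ and repeat. In case (a) stop. Since $s\ge6\log K\ge\log D\ge24$, we have
\begin{equation}\label{eq:p}
p\le\frac{16\,s}{\log D}\le s.
\end{equation}

The potential starts at $1/K$ or more, increases in each step, and never exceeds 1. As $(1+\eta)^D\ge2$, there are at most $D\log K$ steps of type (b). Moreover, the product of the numbers $t$ over all steps of type (c) is at most $K$. In particular the process stops.

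We first bound $s$, which changes only in steps of type (c). In such a step put $\xi:=\log t/\log D\ge1/2$. By \eqref{eq:p}, the new value of $s$ is at most
\[
s+2\log K+2p\log t\le s\,\big(\tfrac43+32\xi\big)\le s\cdot2^{10\xi}=s\cdot t^{10/\log D}.
\]
Hence, throughout the process,
\[
p\le s\le\sigma:=6(\log K)\,K^{10/\log D}.
\]

Next we check that the second side stays large. Assumption \eqref{eq:size} reads $\log|V_2|\ge6\sigma D(\log K)^2$. Each step of type (b) lowers $\log|U_2|$ by at most $5\sigma\log K$. So the sets $W_1,W_2$ from the last step satisfy
\[
\log|W_2|\ge\sigma D(\log K)^2-2\log K\ge\sigma+\log K.
\]
Let $s$ and $p$ have their final values and set $k:=D^{p/8}/2$. This is an integer with $2^{s}/2\le k\le2^sD\le|W_2|$.

Let $B$ consist of $k$ vertices of $W_2$ with the fewest neighbors in $W_1$. Together they have at most $kD^{-p/8}|W_1|=|W_1|/2$ neighbors in $W_1$. Let $A$ consist of the other vertices of $W_1$. Then $(A,B)$ is biindependent and
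\[
|A|\cdot|B|\ge\frac{|W_1|}2\cdot\frac{2^s}2\ge\frac{|U_1|\,2^s}{4K^2}=\frac{K^4|V_1|}4\ge K^3|V_1|.
\]

Finally, each step only requires computing the numbers $y_v$ and $Y_{uv}$ and testing the sets in the proof of Proposition~\ref{prop:step}, where it suffices to consider $t\le K^3$. These numbers are quotients of values of $L$ at explicit polynomials of degree $4m\le r$, and they depend on earlier steps only through the sets $U_1$ and $U_2$. This gives the claimed running time. \hfill\qed

\section{Upper bounds on the approximation ratio.}\label{sec:upper}

We now apply Theorem~\ref{thm:round}, first to the graph itself and then to small random pieces of it. We write $\lambda:=\log\log n$, so that $\Lambda=2^{\lambda^2}$, and we assume that $n$ is large.

\subsection{Proof of Theorem \ref{thm:gap}(i).}

Set $K_0:=2^{\lfloor\gamma\lambda^2/200\rfloor}$ and $K:=K_0^2$. It suffices to show that $g_r(G)\le(n/K_0)\,g(G)$. If $g_r(G)\le(n/K_0)^2$, this follows from Lemma~\ref{lem:starsdp}.

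So assume $g_r(G)>n^2/K$. Then $|V_1|\cdot|V_2|>n^2/K$, and hence $|V_1|,|V_2|\ge n/K$. Let $D$ be the power of 4 with $(\log n)^{\gamma/2}\le D<4(\log n)^{\gamma/2}$. For large $n$ we have $K\ge D\ge2^{24}$ and $4D\log(2K)\le(\log n)^\gamma\le r$. Moreover $K^{10/\log D}\le(\log n)^{1/5}$. So the right-hand side of \eqref{eq:size} is at most $(\log n)^{0.7+o(1)}$, and \eqref{eq:size} holds. Theorem~\ref{thm:round} now gives $g(G)\ge K^3|V_1|\ge K^2n$, while $g_r(G)\le n^2$. \hfill\qed

\subsection{Proof of Theorem \ref{thm:alg}.}

By the reduction recalled in the introduction it suffices to treat $g(G)$. Let $D$ be the power of 4 with $(\log n)^{1/8}\le D<4(\log n)^{1/8}$, and set
\[
K_0:=2^{\lfloor\lambda^2/1000\rfloor},\qquad K:=4K_0^2,\qquad r:=4D\log(2K),\qquad M:=2^{\lceil\sqrt{\log n}\,\rceil}.
\]
Then $K\ge D\ge2^{24}$ and $K^{10/\log D}\le(\log n)^{0.16+o(1)}$. So the right-hand side of \eqref{eq:size} is at most $\log M$. Also $r=(\log n)^{1/8+o(1)}$, and thus $M^{O(r)}=n^{o(1)}$.

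The algorithm returns the best of the following candidates.
\begin{enumerate}
\item A largest star is a candidate. If $|V_1|$ or $|V_2|$ is less than $n/K_0$, stop.
\item Partition $V_2$ into blocks with sizes in $[M,2M)$. Draw $M^4$ vertices from $V_1$, independently and uniformly. Let $V_1'$ be the resulting list, where repetitions count as distinct vertices.
\item For each block $Z$, let $G_Z$ be the bipartite graph between $V_1'$ and $Z$, and compute $L\in\calL_r(G_Z)$ by Lemma~\ref{lem:solve}. If its value is at least $|V_1'|\cdot|Z|/K$, use Theorem~\ref{thm:round} to get a pair $(A',B')$ in $G_Z$. Then $B'$, together with all its common non-neighbors in $V_1$, is a candidate.
\end{enumerate}
Each graph $G_Z$ has $M^{O(1)}$ vertices, so the running time is polynomial.

Let $(A^*,B^*)$ be optimal for $g(G)$. If $\min\{|A^*|,|B^*|\}<n/K_0$, then the star has ratio at most $n/K_0$ by Lemma~\ref{lem:star}. So assume $|A^*|,|B^*|\ge n/K_0$, and fix a block $Z$ with $|B^*\cap Z|\ge|Z|/K_0$.

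For $B\subseteq Z$, let $\pi(B)$ and $\pi'(B)$ be the fractions of $V_1$ and of $V_1'$ with no neighbor in $B$. By Hoeffding's inequality, with probability at least $1-2^{2M}\cdot2e^{-M^2/2}=1-o(1)$ we have
\[
|\pi(B)-\pi'(B)|\le\frac1{2M}\qquad\text{for all }B\subseteq Z.
\]
Assume this holds. Then $\pi'(B^*\cap Z)\ge1/(2K_0)$, so $g(G_Z)\ge2|V_1'|\cdot|Z|/K\ge1$. Hence the value of $L$ is at least $g(G_Z)/2\ge|V_1'|\cdot|Z|/K$, and step~3 finds $B'\subseteq Z$ with $\pi'(B')|B'|\ge K^3$. Since $|B'|<2M$, the corresponding candidate has product
\[
\pi(B')\,|V_1|\cdot|B'|\ge(K^3-1)\,|V_1|\ge K_0\,n\ge\frac{K_0}{n}\,g(G).
\]
As $K_0\ge\Lambda^{1/1000}/2$, the theorem follows. \hfill\qed

\section{Graphs with a large gap.}\label{sec:lower}

In this section we prove Theorem~\ref{thm:gap}(ii). We first describe one scale, which is a random system of linear constraints. We then combine several scales into one graph and bound $g(G)$ and $g_r(G)$ in turn.

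Throughout, $n$ is large, $q$ is the power of two with $(\log n)^2\le q<2(\log n)^2$, and $\F$ is the field with $q$ elements. Let $\calR\subseteq\F^\F$ be the Reed--Solomon code formed by the value tables of the polynomials of degree less than 20. It has $q^{20}$ elements. Any 20 coordinates of a codeword can be prescribed freely, so every nonzero vector of the dual code $\calR^\perp$ has at least 21 nonzero entries.

\subsection{Random linear systems.}

\begin{definition}
{\em A {\em system of size $N$} has variables $z_{t,i}\in\F$ for $t\in\F$ and $i\in[N]$. Its set of {\em literals} is $\Omega:=\F\times[N]\times\F$, and we write $\omega:=|\Omega|=Nq^2$. An assignment $z$ determines the set
\[
S(z):=\{(t,i,z_{t,i}):t\in\F,\ i\in[N]\}\subseteq\Omega,
\]
which has size $\omega/q$. The system has $2\omega^3$ constraints. A {\em constraint} $\kappa$ is given by $i_t\in[N]$ and $b_t\in\F$ for each $t\in\F$, and i{}t is {\em satisfied} by $z$ if $(z_{t,i_t}-b_t)_{t\in\F}\in\calR$. The {\em patterns} of $\kappa$ are the sets
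\[
e(\kappa,\rho):=\{(t,i_t,b_t+\rho_t):t\in\F\}\subseteq\Omega\qquad(\rho\in\calR).
\]
The system is {\em random} if all $i_t$ and $b_t$ of all constraints are independent and uniform.}
\end{definition}

Note that $S(z)$ contains exactly one pattern of $\kappa$ if $z$ satisfies $\kappa$, and none otherwise.

\begin{lemma}\label{lem:random}
Assume $q^4\le N$ and $\omega\le\sqrt n$. With probability $1-O(N^{-1/2})$, a random system of size $N$ has the following two properties.
\begin{description}
\item[(i)] Every $S\subseteq\Omega$ with $|S|\le\omega/2$ contains $e(\kappa,\rho)$ for at most a fraction $\omega^{-2}$ of the pairs $(\kappa,\rho)$.
\item[(ii)] Any $s\le N^{1/4}$ constraints together involve at least $(q-10)s$ distinct variables.
\end{description}
\end{lemma}
\begin{proof}
(i) Fix $S$ and $\rho$. The $q$ elements of $e(\kappa,\rho)$ are independent, and each is uniform in its slice $\{t\}\times[N]\times\F$. By the arithmetic-geometric mean inequality they all lie in $S$ with probability at most $2^{-q}$. So the probability that $2\omega$ different constraints have a pattern inside $S$ is at most $(2\omega^3q^{20}2^{-q})^{2\omega}\le2^{-2\omega}$. Take a union bound over the at most $2^\omega$ sets $S$, and note that $2\omega$ constraints form a fraction $\omega^{-2}$ of all constraints.

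(ii) Fix $s$ constraints and expose their $qs$ variables one by one. Each repeats an earlier one with conditional probability at most $s/N$. So the probability of $10s$ or more repetitions is at most
\[
\binom{qs}{10s}\Big(\frac sN\Big)^{10s}\le\Big(\frac{qs}N\Big)^{10s}\le N^{-5s}.
\]
There are $2\omega^3\le2N^{9/2}$ constraints, so (ii) fails with probability at most $\sum_{s\ge1}(2N^{-1/2})^s$.
\end{proof}

Property (ii) makes the system look satisfiable to low-degree arguments. This is the method of \cite{Grigoriev,Schoenebeck,Tulsiani}, and we prove the version we need in Appendix~\ref{app:functional}. Given several systems on disjoint variables, let $\calF_\Delta$ be the span of the real functions of the joint assignment that depend on at most $\Delta$ variables. Let $\mathbf 1_\kappa$ be the indicator function of the assignments that satisfy $\kappa$.

\begin{lemma}\label{lem:functional}
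Let $\Delta\ge q$ be even. Assume that each of the systems has size at least $(2\Delta)^4$ and satisfies Lemma~\ref{lem:random}(ii). Then there is a linear map $\pE:\calF_\Delta\to\R$ such that $\pE(1)=1$,
\[
\pE(\varphi^2)\ge0\ \text{ for }\varphi\in\calF_{\Delta/2},\qquad \pE(\mathbf 1_\kappa\varphi)=\pE(\varphi)\ \text{ for all constraints }\kappa\text{ and }\varphi\in\calF_{\Delta-q}.
\]
\end{lemma}

\subsection{Combining the scales.}\label{sec:combine}

Fix an integer $N_1\ge q^4$ with $N_1q^2\le\sqrt n$. Set $N_j:=N_1^{2^{j-1}}$ and $\omega_j:=N_jq^2$, and let $J$ be the largest index with $\omega_J\le\sqrt n$. Then
\begin{equation}\label{eq:scales}
\omega_{j+1}\le\omega_j^2,\qquad\omega_J^2>\sqrt n,\qquad J\le\log\log n.
\end{equation}
For $j\in[J]$ take a system of size $N_j$, with set of literals $\Omega_j$. Put $\tau:=\lceil\log n\rceil+2$.

Let $|V_1|=\lfloor n/2\rfloor$ and $|V_2|=\lceil n/2\rceil$. For each vertex $w$ and each $j\in[J]$ we draw two \emph{labels}, all independently:
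\begin{itemize}
\item a pattern $e_j(w)=e(\kappa,\rho)$, for a uniform pair $(\kappa,\rho)$ of the $j$th system;
\item a set $T_j(w)$, formed by $\tau$ independent uniform elements of $\Omega_j$.
\end{itemize}
The graph $G$ has an edge between $u\in V_1$ and $v\in V_2$ when
\[
e_j(u)\cap T_j(v)\ne\emptyset\quad\text{or}\quad e_j(v)\cap T_j(u)\ne\emptyset\qquad\text{for some }j\in[J].
\]
Thus a vertex claims that the literals in its patterns are true and that those in its sets $T_j$ are false, and edges join conflicting claims. Scale $j$ will exclude the large pairs whose smaller side has size between $\omega_j$ and $\omega_{j+1}$.

\begin{lemma}\label{lem:sound}
Assume that all $J$ systems satisfy Lemma~\ref{lem:random}(i). Then $g(G)\le\omega_1n$ with probability at least $1-2J\,2^{-\omega_1}$ over the labels.
\end{lemma}
\begin{proof}
For each $j$ consider the following two events.
\begin{enumerate}
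\item The sets $T_j(w)$ of any $\omega_j$ vertices cover more than half of $\Omega_j$.
\item For every $S\subseteq\Omega_j$ with $|S|\le\omega_j/2$, fewer than $t_j:=\max\{6n/\omega_j^2,\,2\omega_j\}$ vertices $w$ satisfy $e_j(w)\subseteq S$.
\end{enumerate}
By a union bound, the first event fails with probability at most $2^{\omega_j}n^{\omega_j}2^{-\tau\omega_j}\le2^{-\omega_j}$. In the second event, the count for a fixed $S$ is binomial with mean at most $t_j/6$. By the Chernoff bound it reaches $t_j$ with probability at most $2^{-t_j}$. So the second event also fails with probability at most $2^{-\omega_j}$.

Assume that all these events hold. Let $(A,B)$ be biindependent, with $k:=|A|\le l:=|B|$; the other case is symmetric. If $k<\omega_1$, then $kl\le\omega_1n$. Otherwise let $j\le J$ be the largest index with $\omega_j\le k$, and let $S$ be the complement in $\Omega_j$ of $\bigcup_{u\in A}T_j(u)$. Then $|S|<\omega_j/2$, and $e_j(v)\subseteq S$ for all $v\in B$. Hence $l<t_j$.

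If $l<2\omega_j$, then $kl\le4n$. If not, then $l<6n/\omega_j^2$, and we use \eqref{eq:scales}. For $j<J$ we have $k<\omega_{j+1}\le\omega_j^2$, so $kl\le6n$. For $j=J$ we have $l<6\sqrt n$, so $kl\le36n$. As $\omega_1\ge36$, the lemma follows.
\end{proof}

For a joint assignment $z=(z^1,\dots,z^J)$ and a vertex $w$, let $\varphi_w(z)\in\{0,1\}$ indicate that all claims of $w$ are correct, that is,
\[
e_j(w)\subseteq S(z^j)\quad\text{and}\quad T_j(w)\cap S(z^j)=\emptyset\qquad\text{for all }j\in[J].
\]
The function $\varphi_w$ depends on at most $J(q+\tau)\le2Jq$ variables, and $\varphi_u\varphi_v=0$ for every edge $\{u,v\}$. Let $\sat_j(z)$ be the fraction of the constraints of the $j$th system that $z^j$ satisfies. For fixed $z$, averaging over the labels of $w$ gives
\begin{equation}\label{eq:mean}
\E\,\varphi_w(z)=\theta\prod_{j=1}^J\sat_j(z),\qquad\text{where}\quad\theta:=q^{-20J}(1-1/q)^{\tau J}\ge\Lambda^{-40-o(1)}.
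\end{equation}
For the last inequality we used $J\le\log\log n$, $\log q\le2\log\log n+1$ and $\tau J=o(q)$.

\subsection{Proof of Theorem \ref{thm:gap}(ii).}

Take $N_1:=(rq^2)^4$. Then $\omega_1=r^4q^{10}\le r^4(\log n)^{21}\le\sqrt n$. Fix systems that have both properties in Lemma~\ref{lem:random}. Set $\Delta:=4rJq$, so that $(2\Delta)^4\le N_1$, and let $\pE$ be given by Lemma~\ref{lem:functional}. It does not depend on the labels.

For any choice of the labels, define
\[
L(P):=\pE\big(P((\varphi_w)_{w\in V_1\cup V_2})\big)\qquad(P\in\R[x]_{2r}).
\]
The substitution $x_w\mapsto\varphi_w$ maps $\R[x]_{2r}$ into $\calF_\Delta$, maps $\R[x]_r$ into $\calF_{\Delta/2}$, and sends $I_{G,2r}$ to zero. Hence $L\in\calL_r(G)$.

Let $u\in V_1$ and $v\in V_2$. Their labels are independent, so \eqref{eq:mean} and linearity give
\[
\E\,L(x_ux_v)=\theta^2\,\pE\Big(\prod_{j=1}^J\sat_j^2\Big)=\theta^2.
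\]
Indeed, $\prod_j\sat_j^2$ is an average of products of $2J\le\Delta/q$ functions $\mathbf 1_\kappa$, and $\pE$ maps each such product to 1.

So the random variable $L(x(V_1)x(V_2))/(|V_1|\cdot|V_2|)$ has mean $\theta^2$. It never exceeds 1, and therefore it is at least $\theta^2/2$ with probability at least $\theta^2/2$. This probability is larger than $2J\,2^{-\omega_1}$. By Lemma~\ref{lem:sound}, some choice of the labels gives both
\[
g(G)\le\omega_1n\le r^4(\log n)^{21}n\qquad\text{and}\qquad g_r(G)\ge\frac{\theta^2}2\,|V_1|\cdot|V_2|\ge\frac{n^2}{\Lambda^{81}}.
\]
This completes the proof. \hfill\qed

\subsection{Planted systems and general algorithms.}

A \emph{planted} system is drawn as follows. First choose a uniform assignment $z$. Then generate the constraints independently. With probability $1/2$ a constraint is uniform among those satisfied by $z$, and otherwise it is uniform among all constraints. The second option provides noise that prevents a direct use of Gaussian elimination.

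\begin{proposition}\label{prop:planted}
Assume that $g(G)$ can be approximated within $n/\Lambda^{82}$ in randomized polynomial time. Then for every large $n$ there are a size $N$ with $\Lambda\le N\le\sqrt n$ and a randomized test, running in time $n^{O(1)}\le2^{N^{o(1)}}$, whose acceptance probabilities on a planted and on a random system of size $N$ differ by at least $1/(2\log\log n)$.
\end{proposition}
\begin{proof}
Take $N_1:=\lceil\Lambda\rceil$. Given $J$ systems, build $G$ as in Section~\ref{sec:combine}, run the approximation algorithm, and accept if it returns a pair with product larger than $\omega_1n=\Lambda^{1+o(1)}n$.

If all systems are random, then this test accepts with probability $o(1)$, by Lemmas~\ref{lem:random} and~\ref{lem:sound}. Now let all systems be planted, with joint assignment $z$. With probability $1-o(1)$ we have $\sat_j(z)\ge1/3$ for all $j$. By \eqref{eq:mean}, the vertices $w$ then satisfy $\varphi_w(z)=1$ independently with probability at least $\theta\,3^{-J}\ge\Lambda^{-40-o(1)}$. These vertices form a biindependent pair. So $g(G)\ge n^2\Lambda^{-80-o(1)}$ with probability $1-o(1)$, and the test accepts with probability at least $2/3-o(1)$.

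Replace the random systems by planted ones, one at a time. For some $j$ the acceptance probability changes by at least $1/(2J)$. The desired test has $N=N_j$ and samples the other $J-1$ systems itself. Finally, $N\ge\Lambda$ gives $\log n\le2^{\sqrt{\log N}}=N^{o(1)}$.
\end{proof}

We know of no such test. By Lemmas~\ref{lem:random} and~\ref{lem:functional}, sums of squares of degree $o(N^{1/4})$ cannot even certify that a random system is unsatisfiable. We point out, however, that the arity and the field size of these systems grow slowly with $N$. So the hardness of this detection problem is not one of the standard assumptions of constant arity.

\section{Concluding remarks.}\label{sec:concluding}

We have shown that $g(G)$ can be approximated within $n/(\log n)^{\Omega(\log\log n)}$ in polynomial time, and that this is what the Lasserre bounds of polylogarithmic order achieve in the worst case.

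The graphs of Theorem~\ref{thm:gap}(ii) also bear on an application discussed in \cite{LPV}. The number of biindependent pairs needed to cover the non-edges between $V_1$ and $V_2$ is a lower bound on the nonnegative rank of any nonnegative matrix with that support. One can estimate it from below by dividing the number of non-edges by an upper bound on $g(G)$. Our graphs have at least $g_r(G)\ge n^2/\Lambda^{81}$ non-edges, so the covering number is at least $n/(r^4\Lambda^{82})$. The estimate obtained from $g_r(G)$ is at most $\Lambda^{81}$.

Several questions remain. The main one is whether the ratio $n/\Lambda^{O(1)}$ is hard under a worst-case assumption, such as the Exponential Time Hypothesis. For this one would need a worst-case substitute for the systems of Section~\ref{sec:lower} at every scale. It would also be interesting to know the gap of $g_r(G)$ at constant orders $r$, and the correct constant in the exponent of $\Lambda$. Finally, our algorithm uses randomness only to sample $V_1$, and we do not know how to avoid this.

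\appendix

\section{Proof of Lemma \ref{lem:functional}.}\label{app:functional}

Let $\calX$ be the set of all variables. Let $\psi(a):=(-1)^{\mathrm{Tr}(a)}$, where $\mathrm{Tr}$ is the trace from $\F$ to $\F_2$. For $\alpha\in\F^\calX$, let $|\alpha|$ be the number of its nonzero entries and set $\chi_\alpha(z):=\psi(\alpha\cdot z)$. The functions $\chi_\alpha$ with $|\alpha|\le\Delta$ form a basis of $\calF_\Delta$, and $\chi_\alpha\chi_{\alpha'}=\chi_{\alpha+\alpha'}$.

A \emph{combination} $\beta$ assigns a vector $\beta^\kappa\in\calR^\perp$ to each constraint $\kappa$. Write $|\beta|$ for the number of constraints with $\beta^\kappa\ne0$. Let $z^\kappa_t$ and $b^\kappa_t$ be the variables and the constants in $\kappa$. Define $\alpha(\beta)\in\F^\calX$ and $\epsilon(\beta)\in\{\pm1\}$ by
\[
\alpha(\beta)\cdot z=\sum_{\kappa,t}\beta^\kappa_tz^\kappa_t,\qquad\epsilon(\beta)=\psi\Big(\sum_{\kappa,t}\beta^\kappa_tb^\kappa_t\Big).
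\]
Then $\alpha(\beta+\beta')=\alpha(\beta)+\alpha(\beta')$ and $\epsilon(\beta+\beta')=\epsilon(\beta)\epsilon(\beta')$. By orthogonality of characters, $\mathbf 1_\kappa$ is the average of $\epsilon(\beta)\chi_{\alpha(\beta)}$ over the combinations $\beta$ supported on $\kappa$.

We claim that
\begin{equation}\label{eq:expansion}
|\alpha(\beta)|\ge|\beta|\qquad\text{whenever }|\beta|\le2\Delta.
\end{equation}
Put $s:=|\beta|$. Apply Lemma~\ref{lem:random}(ii) within each system. Among the $qs$ occurrences of variables in the $s$ constraints of $\beta$, at most $10s$ repeat an earlier one. So at most $20s$ occurrences belong to variables that occur more than once. At least $21s$ occurrences have a nonzero coefficient $\beta^\kappa_t$. Hence at least $s$ of these do not cancel, which proves \eqref{eq:expansion}.

Call $\alpha$ \emph{derivable} if $|\alpha|\le\Delta$ and $\alpha=\alpha(\beta)$ for some $\beta$ with $|\beta|\le2\Delta$. By \eqref{eq:expansion}, in fact $|\beta|\le\Delta$. This $\beta$ is unique, by \eqref{eq:expansion} applied to the difference of two choices. Define $\pE(\chi_\alpha):=\epsilon(\beta)$ in this case, and $\pE(\chi_\alpha):=0$ if $\alpha$ is not derivable. Then $\pE(1)=1$. If $\alpha,\alpha'$ are derivable and $|\alpha+\alpha'|\le\Delta$, then $\alpha+\alpha'$ is derivable as well, and
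\begin{equation}\label{eq:mult}
\pE(\chi_{\alpha+\alpha'})=\pE(\chi_\alpha)\,\pE(\chi_{\alpha'}).
\end{equation}

Since $\F$ has characteristic 2, it follows that the relation ``$\alpha+\alpha'$ is derivable'' is an equivalence relation on the vectors with $|\alpha|\le\Delta/2$. For each such $\alpha$ put $\epsilon_\alpha:=\pE(\chi_{\alpha+\alpha_0})$, where $\alpha_0$ is a fixed representative of the class of $\alpha$. By \eqref{eq:mult}, $\pE(\chi_\alpha\chi_{\alpha'})$ equals $\epsilon_\alpha\epsilon_{\alpha'}$ for equivalent vectors, and it is 0 for inequivalent ones. So for $\varphi=\sum_\alpha c_\alpha\chi_\alpha\in\calF_{\Delta/2}$ we get
\[
\pE(\varphi^2)=\sum_{\text{classes }\mathcal C}\Big(\sum_{\alpha\in\mathcal C}c_\alpha\epsilon_\alpha\Big)^2\ge0.
\]

Finally, let $\beta$ be supported on one constraint $\kappa$ and let $|\alpha|\le\Delta-q$. Then $\alpha(\beta)$ is derivable, and $\alpha+\alpha(\beta)$ is derivable if and only if $\alpha$ is. By \eqref{eq:mult} we get $\pE(\epsilon(\beta)\chi_{\alpha(\beta)}\chi_\alpha)=\pE(\chi_\alpha)$. Averaging over $\beta$ gives $\pE(\mathbf 1_\kappa\chi_\alpha)=\pE(\chi_\alpha)$, as required. \hfill\qed

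\end{document}
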